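\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{standing}[thm]{Standing assumptions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}

\begin{document}

\title[Superrigidity for arbitrary measurable cocycles]
{Superrigidity for arbitrary measurable cocycles \\
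over ergodic actions of Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let a connected Lie group $G$ act on a probability space, preserving
the measure. Suppose the noncompact simple factors of a Levi subgroup
all have real rank at least two, and their product $L$ is ergodic. We
prove that every Borel cocycle into $\GL_n(\real)$ is cohomologous to a
homomorphism of the universal cover of $G$, modulo a compact group that
centralizes the image. Nothing is assumed about the integrability or the
Zariski hull of the cocycle. In particular, the Zariski hull of a
cocycle of $L$ is always reductive. The main step is to show that
integrability is automatic: over an ergodic action of a semisimple
Kazhdan group without compact factors, every cocycle is cohomologous to
a square-integrable one.
\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
In this paper, a \emph{$G$-space} is a standard Borel space $X$ with a
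Borel right action of $G$ and an invariant probability measure $\mu$. A
\emph{cocycle} is a Borel map $\alpha\colon X\times G\to H$ such that,
for each $g,h\in G$, the identity
$\alpha(x,gh)=\alpha(x,g)\,\alpha(xg,h)$ holds a.e. For a Borel map
$\phi\colon X\to H$, put
$$\alpha^\phi(x,g)=\phi(x)^{-1}\alpha(x,g)\,\phi(xg).$$
A cocycle $\beta$ is \emph{cohomologous} to $\alpha$ if, for some $\phi$
and every $g$, we have $\beta(\cdot,g)=\alpha^\phi(\cdot,g)$ a.e.

Suppose $X$ is ergodic and $H\subset\GL_n(\real)$. Among the
Zariski-closed subgroups of $\GL_n(\real)$ that contain the range of a
cocycle cohomologous to $\alpha$ in $\GL_n(\real)$, the minimal ones are
all conjugate \cite[\S9.2]{ZBook}. Any of them is called the
\emph{Zariski hull} of $\alpha$. We call $\alpha$ \emph{Zariski dense}
if the range of each cocycle cohomologous to it in $H$ generates a
Zariski-dense subgroup of $H$.
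\end{defn}

Zimmer's superrigidity theorem \cite[Thms.~5.2.5 and 9.1.1]{ZBook}
describes those cocycles of a higher-rank semisimple group whose Zariski
hull is reductive. The hypothesis on the hull can be traded for a growth
condition \cite{ZHull}, and the sharpest statement of this kind is due
to Fisher and Margulis.

\begin{defn}\label{Lp-def}
Let $d$ be a continuous, left-invariant pseudometric on $H$, and write
$|h|=d(e,h)$. A cocycle $\alpha\colon X\times G\to H$ is an
\emph{$\LL^p$~cocycle} if, for every compact $\Omega\subset G$, the
function $\sup_{g\in\Omega}|\alpha(\cdot,g)|$ is dominated by a member
of $\LL^p(X)$. For a linear group, the default choice is
$|h|=\max\{\log\|h\|,\log\|h^{-1}\|\}$, with the operator norm.
\end{defn}

\begin{thm}[{Fisher--Margulis \cite[Thm.~1.4]{FM}}]\label{FM}
Let $L$ be a connected, simply connected, semisimple Lie group whose
simple factors all have real rank at least two, let $X$ be an ergodic
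$L$-space, and let $H$ be a Zariski-closed subgroup of $\GL_n(\real)$.
Every $\LL^1$ cocycle $X\times L\to H$ is cohomologous to a cocycle
$\sigma(l)\,\kappa(x,l)$, where $\sigma\colon L\to H$ is a continuous
homomorphism, and $\kappa$ is a cocycle into a compact subgroup that
centralizes $\sigma(L)$.
\end{thm}

Witte \cite[Thm.~1.4 and Cor.~1.6]{Witte} carried superrigidity over to
groups that are not semisimple. His final result requires the restriction
of the cocycle to $L$ to have a reductive Zariski hull, and he points
out that it is unknown, even for semisimple groups, whether this is
automatic. Our main theorem needs neither this hypothesis nor
integrability. It also dispenses with Zariski density, with the
assumptions on the center of $L$ and on the compact normal subgroups of
$H$, and with the passage to a finite cover of $X$.

\begin{thm}\label{main}
Assume
\begin{itemize}
\item $G$ is a connected Lie group, and $X$ is a $G$-space;
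\item $L$ is generated by the noncompact simple factors of some Levi
subgroup of $G$;
\item each simple factor of $L$ has real rank at least two;
\item $L$ acts ergodically on $X$;
\item $H\subset\GL_n(\real)$ has finite index in its Zariski closure;
and
\item $\alpha\colon X\times G\to H$ is any cocycle.
\end{itemize}
Then, once $G$ is replaced by its universal cover, there exist
\begin{itemize}
\item a continuous homomorphism $\sigma\colon G\to H$;
\item a compact subgroup $K$ of $H$ that centralizes $\sigma(G)$; and
\item a Borel map $\phi\colon X\to H$;
\end{itemize}
with $\alpha^\phi(\cdot,g)\in\sigma(g)K$ a.e., for each $g\in G$.
\end{thm}

The theorem appears to be new already for
$G=\operatorname{SL}_3(\real)$. The first part of the next corollary
answers the question mentioned above.

\begin{cor}\label{cor-hull}
In the setting of Theorem~\ref{main}:
\begin{enumerate}
\item The restriction of $\alpha$ to $X\times L$ has a reductive Zariski
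hull.
\item If $\alpha$ is Zariski dense, and every compact normal subgroup of
$H$ is trivial, then $\alpha$ is cohomologous to a continuous
homomorphism $G\to H$. No cover of $G$ or of $X$ is needed.
\end{enumerate}
\end{cor}

Integrability likewise disappears from the theorem for lattices
\cite[Thm.~1.5]{FM}.

\begin{cor}\label{cor-lattice}
Let $L$ and $H$ be as in Theorem~\ref{FM}, let $\Gamma$ be a lattice in
$L$, and let $X$ be an ergodic $\Gamma$-space. Every cocycle
$X\times\Gamma\to H$ is cohomologous to a cocycle
$\sigma(\gamma)\,\kappa(x,\gamma)$, where $\sigma\colon L\to H$ is a
continuous homomorphism, and $\kappa$ is a cocycle into a compact
subgroup that centralizes $\sigma(L)$.
\end{cor}

We obtain Theorem~\ref{main} by placing Theorem~\ref{FM} between two
new results. The first is the heart of the paper. Its target need not be
linear, and it allows the Kazhdan groups of real rank one.

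\begin{thm}\label{integrable}
Assume
\begin{itemize}
\item $L$ is a connected semisimple Lie group, each simple factor of
which either has real rank at least two, or is locally isomorphic to
$\Sp(m,1)$, $m\ge2$, or to $F_4^{-20}$;
\item $X$ is an ergodic $L$-space;
\item $H$ is a second countable, locally compact group, with a
continuous, left-invariant pseudometric $d$; and
\item $1\le p<\infty$, with $p<4$ if $L$ has a factor of real rank one.
\end{itemize}
Then every cocycle $\alpha\colon X\times L\to H$ is cohomologous to an
$\LL^p$ cocycle.
\end{thm}

The second passes from $L$ to $G$, with no restriction on the rank.

\begin{thm}\label{reduction}
Assume
\begin{itemize}
\item $G$ is a connected, simply connected Lie group, and $X$ is a
$G$-space;
\item $L$ is generated by the noncompact simple factors of some Levi
subgroup of $G$, and acts ergodically on $X$;
\item $H$ is a closed subgroup of $\GL_n(\real)$, and
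$\alpha\colon X\times G\to H$ is a cocycle;
\item $\sigma\colon L\to H$ is a continuous homomorphism whose image is
centralized by a compact subgroup $K_1$ of $H$; and
\item $\alpha(\cdot,l)\in\sigma(l)K_1$ a.e., for each $l\in L$.
\end{itemize}
Then there are a closed subgroup $K$ of $K_1$, a Borel map
$\phi\colon X\to K_1$, and an extension of $\sigma$ to a continuous
homomorphism $G\to C_H(K)$, with
$\alpha^\phi(\cdot,g)\in\sigma(g)K$ a.e., for each $g\in G$.
\end{thm}

This contains \cite[Thm.~1.4]{Witte} (see \S\ref{final}). There it is
assumed, in addition, that $\alpha$ is Zariski dense, and that $H$ is
connected, has finite index in its Zariski closure, has no compact
normal subgroups, and equals $(\operatorname{Rad}H)\,\sigma(L)K_1$.

\begin{rem}
Ergodicity of $G$ is not enough in Theorem~\ref{main}; see the remark
after \cite[Cor.~1.6]{Witte}.

As for the rank, Fisher and Hitchman \cite[Thm.~1.3]{FH}, building on
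Corlette and Zimmer \cite{CZ}, announced a version of Theorem~\ref{FM}
for $\LL^2$ cocycles of semisimple Kazhdan groups without compact
factors. Theorem~\ref{integrable} shows that the $\LL^2$ hypothesis can
always be arranged, a possibility raised, for measure equivalence, in
\cite[\S1.1]{BFS}. Wherever the announced theorem applies to $L$, our
proof therefore gives the conclusion of Theorem~\ref{main}. Since
\cite{FH} only outlines its proof, we do not claim this extension as a
theorem, and nothing below depends on it.
\end{rem}

Here is the idea behind Theorem~\ref{integrable}. We choose $\phi(x)$ to
be a ``center'' of the values of the cocycle on a sphere of large radius
$t$ in the orbit of $x$. Two points of such a sphere are joined by a
path that stays far from $x$, and has length $O(t)$ in higher rank and
$O(e^t)$ in rank one. Averages over these spheres converge at the faster
rate $e^{-2t}$. So, for most $x$, most of the paths miss the small set
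where the cocycle is large, and taking centers shrinks that set. We then
iterate.

Several ingredients have precedents. The higher-rank paths are the
familiar ones that give linear divergence (see \cite{DMS}). Moving along
walls far from the origin is central to Lafforgue's strong property~(T)
\cite{Laf}, and Leuzinger and Young \cite{LY} use exponential mixing to
keep random flats away from the cusps. For the cocycle attached to a
lattice, integrability was established by Shalom \cite{Sh1,Sh2}, from
the geometry of the lattice. In Theorem~\ref{reduction}, the use of
recurrence under a unipotent subgroup comes from \cite{Witte}. The
principle that a commuting element normalizes a minimal range goes back
to Margulis and Zimmer, and is systematized in \cite{BF}.

Section~\ref{prelim} collects known facts and constructs the paths.
Section~\ref{main-case} proves Theorem~\ref{integrable} in the case
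needed for Theorem~\ref{main}. Everything else is proved in
Section~\ref{remaining}.

\section{Preliminaries}\label{prelim}

The first three results are used only in Section~\ref{remaining}.

\begin{thm}[{Moore \cite[Thm.~1.1]{Moore}}]\label{Moore}
Let $L$ be a connected semisimple Lie group, and let $E$ be a nilpotent
element of its Lie algebra that has a nonzero component in every simple
ideal. Then $\exp(\real E)$ is ergodic on every ergodic $L$-space.
\end{thm}

\begin{thm}[{Zimmer \cite[Cor.~3.8]{ZExt}}]\label{minimal}
Over an ergodic $L$-space $X$, every cocycle into a compact metrizable
group $K_1$ is cohomologous to a cocycle $\kappa$ into a closed subgroup
$K$, such that the action $(x,k)l=(xl,k\kappa(x,l))$ on $X\times K$ is
ergodic for the product of $\mu$ with Haar measure.
\end{thm}

\begin{thm}[{Borel density, cf.~\cite[Cor.~2.6]{Dani}}]\label{BDT}
Let $S\subset\GL_n(\real)$ be connected and semisimple, without compact
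factors, and let $J$ be a Zariski-closed subgroup. If $S$ preserves a
probability measure on $\GL_n(\real)/J$, then $S$ fixes a point there.
\end{thm}

\begin{thm}[Cowling, Kostant]\label{decay}
Let $S$ be a connected simple Lie group with finite center, of one of
the types allowed in Theorem~\ref{integrable}, and let $K_S$ be the
stabilizer of a point $o$ in its symmetric space. There are $C,\eta>0$
such that
$$|\langle\pi(g)v,w\rangle|\le Ce^{-\eta\dist(o,go)}\|v\|\,\|w\|$$
whenever $\pi$ is a unitary representation with no nonzero invariant
vectors, and $v,w$ are $K_S$-fixed.

If $S$ has real rank one, let $\pm\lambda,\pm2\lambda$ be the roots of a
Cartan subspace $\mathfrak a$ at $o$, and scale the metric so that
$\dist(o,(\exp Y)o)=|\lambda(Y)|$ for $Y\in\mathfrak a$. Then one may
take $\eta=2$.
\end{thm}

For higher rank, see \cite{Cowling,CHH}. Because the value of $\eta$
matters in rank one, we recall where it comes from. The root
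multiplicities $(m_\lambda,m_{2\lambda})$ are $(4m-4,3)$ or $(8,7)$. Put
$\rho=\frac12m_\lambda+m_{2\lambda}$ and $s_0=\frac12m_\lambda+1$. By
Kostant \cite{Kostant} (see also \cite[Thm.~1]{FJK}), a nonconstant,
positive-definite spherical function $\varphi_s$ has
$|\operatorname{Re}s|\le s_0$. Hence
$|\varphi_s(g)|\le\varphi_{s_0}(g)\le Ce^{-(\rho-s_0)\dist(o,go)}$, and
$\rho-s_0$ is $2$ or $6$. The bound for $\pi$ follows by direct integral
decomposition.

\begin{standing}\label{standing}
From here through \S\ref{rank-one}, we work in the setting of
Theorem~\ref{integrable}. By \cite[Thm.~B.9]{ZBook}, we may assume the
cocycle identity holds everywhere. Each compact subset of $L$ is the
image of a compact subset of the universal cover, so we may also assume
$L$ is simply connected. Then $L$ is the direct product of its simple
factors $L_1,\dots,L_r$, and those of real rank one have finite center.
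For integers $t\ge1$, put
$$\ell(t)=\begin{cases}
t&\text{if no $L_i$ has real rank one},\\
e^t&\text{otherwise.}\end{cases}$$
\end{standing}

\begin{lem}\label{nu}
Each simple factor $S$ of $L$ carries a compactly supported probability
measure $\nu_S$ such that, for some constant $C$,
$$\|\pi(\nu_S*\delta_g*\nu_S)\|\le Ce^{-2\dist(o,go)}$$
for all $g\in S$ and all unitary representations $\pi$ with no nonzero
invariant vectors. Here the metric is that of Theorem~\ref{decay} in
rank one, and is suitably rescaled in higher rank.
\end{lem}

\begin{proof}
In rank one, take the Haar measure of $K_S$. In higher rank, the center
may be infinite. Let $\bar S=S/Z(S)$, and let $\nu_S$ be the image of the
Haar measure of $K_{\bar S}$ under a Borel section $K_{\bar S}\to S$
with relatively compact range. We may assume $\pi$ is irreducible. It is
nontrivial, hence infinite dimensional, and $Z(S)$ acts by scalars. So
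$\pi\otimes\bar\pi$ is a representation of $\bar S$ with no nonzero
invariant vectors. Let $\Pi$ be the projection onto its
$K_{\bar S}$-fixed vectors. For unit vectors $v$ and $w$,
\begin{align*}
|\langle\pi(\nu_S*\delta_g*\nu_S)v,w\rangle|^2
&\le\iint|\langle\pi(kgk')v,w\rangle|^2\,d\nu_S(k)\,d\nu_S(k')\\
&=\bigl\langle(\pi\otimes\bar\pi)(g)\,\Pi(v\otimes\bar v),
\Pi(w\otimes\bar w)\bigr\rangle,
\end{align*}
which is at most $Ce^{-\eta\dist(o,go)}$. Now multiply the metric by
$\eta/4$.
\end{proof}

\begin{notation}
Let $\nu$ be the product of the measures $\nu_{L_i}$. Let
$(\pi(g)v)(x)=v(xg)$ be the representation of $L$ on the space
$\LL^2_0(X)$ of functions of mean zero, and put
$\theta(g)=\|\pi(\nu*\delta_g*\nu)\|$.
\end{notation}

By ergodicity, $\LL^2_0(X)$ is an orthogonal sum of $L$-invariant
subspaces $\mathcal H_1,\dots,\mathcal H_r$, where $\mathcal H_i$ has no
nonzero $L_i$-invariant vectors. Therefore, for $g=(g_1,\dots,g_r)$,
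\begin{equation}\label{theta}
\theta(g)\le C\max_i e^{-2\dist(o_i,\,g_io_i)}.
\end{equation}

\begin{lem}\label{chains}
There is an element $a\in L$ with the following property. Given a
compact set $\Omega\subset L$ and a neighborhood $V$ of $e$, there is a
constant $C$ such that, for each integer $t\ge1$, there are Borel maps
$\gamma_0,\dots,\gamma_N\colon\Omega\to L$, with $1\le N\le C\ell(t)$,
satisfying
$$\gamma_0(g)=a^t,\quad\gamma_N(g)=ga^t,\quad
\gamma_{j-1}(g)^{-1}\gamma_j(g)\in V,\quad
\theta(\gamma_j(g))\le Ce^{-2t}.$$
\end{lem}

\begin{proof}
Consider first a single simple factor $S$, equipped with a
left-invariant Riemannian metric. Let $\mathfrak s$ be its Lie algebra,
$\mathfrak a$ a Cartan subspace at $o$, and
$\mathfrak a_1=\{Y\in\mathfrak a:\dist(o,(\exp Y)o)=1\}$. Fix
$Y_0\in\mathfrak a_1$, and let $a=\exp Y_0$. We claim that, uniformly
for $g$ in a compact set, $a^t$ is joined to $ga^t$ by a path of length
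$O(\ell(t))$, every point $y$ of which satisfies
$\dist(o,yo)\ge t-O(1)$.

In rank one, let
$\mathfrak w=\mathfrak s_{-\lambda}+\mathfrak s_0+\mathfrak s_\lambda$.
This generates $\mathfrak s$, because
$[\mathfrak s_{\pm\lambda},\mathfrak s_{\pm\lambda}]
=\mathfrak s_{\pm2\lambda}$. In higher rank, let $\mathfrak w$ be the
union of $\mathfrak s_0$ and the root spaces. In either case, the
compact symmetric set
$\Sigma=\{\exp Z:Z\in\mathfrak w,\ \|Z\|\le1\}$ generates $S$. By the
Baire category theorem, any given compact set lies in a power
$\Sigma^m$. So it suffices to join $ha^t$ to $h(\exp Z)a^t$, for
$h\in\Sigma^m$ and $Z\in\mathfrak w$ with $\|Z\|\le1$.

In rank one, use the path $h\exp(sZ)a^t$, $0\le s\le1$. Its length is
$\|\Ad(a^{-t})Z\|=O(e^t)$.

In higher rank, some $Y_1\in\mathfrak a_1$ commutes with $Z$, and the
sphere $\mathfrak a_1$ is connected. First follow $h\exp(tY)$, as $Y$
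runs along a great circle from $Y_0$ to $Y_1$. Next follow
$h\exp(sZ)\exp(tY_1)$, $0\le s\le1$, which has length $\|Z\|$. Finally,
follow $h\exp(Z)\exp(tY)$, as $Y$ returns to $Y_0$. The total length is
$O(t)$.

All of these paths lie in $\Sigma^{m+1}\exp(t\mathfrak a_1)$, which
proves the claim.

For $L$ itself, define $a$ and the paths coordinatewise. By
\eqref{theta}, we have $\theta=O(e^{-2t})$ along each path, so
subdividing gives a suitable chain for each $g\in\Omega$. To make the
choice Borel, cover $\Omega$ by finitely many sets $g'a^tVa^{-t}$ with
$g'\in\Omega$. For each $g$, take the first such set that contains $g$,
and use the chain of $g'$, followed by the single point $ga^t$. Repeat
points to give all of the chains the same length.
\end{proof}

\section{Proof of Theorem~\ref{integrable} (The Main Case)}
\label{main-case}

In this section we prove Theorem~\ref{integrable} for all $p$ if $L$ has
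no factor of real rank one, and for $p<2$ in general. The other values
of $p$ are treated in \S\ref{rank-one}.

\begin{notation}
Let $D$ be the support of $\nu$, let $V$ be a compact neighborhood of
$e$, and let $a$ be as in Lemma~\ref{chains}. Fix a compact, symmetric
neighborhood $Q$ of $e$ that contains $a$, $D$, and $D^{-1}VD$, and put
$P=Q^2$. Normalize the (bi-invariant) Haar measure of $L$ so that
$\vol(Q)=1$. All sets and maps below are Borel.

For $f\colon X\to H$, write $F_x(g)=\alpha(x,g)f(xg)$. Then
\begin{equation}\label{F}
F_x(gh)=\alpha(x,g)F_{xg}(h)\quad\text{and}\quad
d\bigl(F_x(g),F_x(gh)\bigr)=|\alpha^f(xg,h)|.
\end{equation}
\end{notation}

\begin{defn}
A function $u\colon X\to[0,\infty]$ \emph{controls} $f$ if
$$|\alpha^f(x,q)|\le u(x)+u(xq)
\quad\text{for all $x\in X$ and $q\in Q$}.$$
(This is modeled on the metric gradient of Haj{\l}asz \cite{Haj}.) We
say that $f$ is \emph{$T$-bounded off} a set $B\subset X$ if
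$|\alpha^f(x,q)|\le T$ whenever $q\in Q$ and $x,xq\notin B$.
\end{defn}

\begin{defn}\label{center}
Given $f\colon X\to H$ and an integer $t\ge0$, put
$$R_t(x,h)=\int_P\int_D d\bigl(h,F_x(ga^tk)\bigr)\,d\nu(k)\,dg,
\qquad u_t(x)=1+\inf_{h\in H}R_t(x,h).$$
These may be infinite. Since
$R_t(x,h)\le R_t(x,h')+\vol(P)\,d(h,h')$, the infimum can be taken over
a fixed dense sequence in $H$. Let $f_t(x)$ be the first term $h$ of
that sequence with $R_t(x,h)\le u_t(x)$. Then $u_t$ and $f_t$ are Borel.
\end{defn}

We will also apply this construction, and the next two results, to
truncated pseudometrics $\min(d,T)$.

\begin{lem}\label{basic}
For every $f$ and every $t\ge0$:
\begin{enumerate}
\item\label{b1} $u_t$ controls $f_t$;
\item\label{b2} $d(f_t(x),f_{t+1}(x))\le u_t(x)+u_{t+1}(x)$; and
\item\label{b3} for all $y\in L$,
$$d\bigl(f(x),\alpha(x,y)f_t(xy)\bigr)\le
1+2\int_{yP}\int_D|\alpha^f(x,ga^tk)|\,d\nu(k)\,dg.$$
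\end{enumerate}
\end{lem}

\begin{proof}
(\ref{b1}) Let $q\in Q$. By \eqref{F} and the triangle inequality,
$$|\alpha^{f_t}(x,q)|\le d\bigl(f_t(x),F_x(ga^tk)\bigr)
+d\bigl(f_t(xq),F_{xq}(q^{-1}ga^tk)\bigr).$$
Integrate over $g\in Q$ and $k\in D$, noting that $Q$ and $q^{-1}Q$ lie
in $P$.

(\ref{b2}) Argue in the same way, with the intermediate point
$F_x(ga^{t+1}k)$, noting that $Q$ and $Qa$ lie in $P$.

(\ref{b3}) Let $h=\alpha(x,y)^{-1}f(x)$. Since $\vol(P)\ge1$, the left
side is
$$d(h,f_t(xy))\le R_t(xy,h)+R_t(xy,f_t(xy))\le1+2R_t(xy,h).$$
By \eqref{F}, $R_t(xy,h)$ is the double integral in the statement.
\end{proof}

The following is the key estimate.

\begin{prop}\label{key}
There are a constant $C_0$ and probability measures $\omega_t$ on $L$,
for $t\ge1$, all independent of $d$ and $f$, such that the operators
$M_tu(x)=\int u(xg)\,d\omega_t(g)$ have these properties:
\begin{enumerate}
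\item the norm of $M_t$ on $\LL^2_0(X)$ is at most $C_0e^{-2t}$; and
\item if $u$ controls $f$, then $u_t\le1+C_0\,\ell(t)\,M_tu$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{chains} with $\Omega=Q^3$, and let
$$\omega_t=\frac1{(N+1)\vol(\Omega)}\sum_{j=0}^N
\int_\Omega\nu*\delta_{\gamma_j(g)}*\nu\;dg.$$
The first property follows from the bound on $\theta(\gamma_j(g))$.

Let $g\in\Omega$ and $k,k_0,\dots,k_N\in D$. Consecutive terms of the
sequence $k\gamma_j(g)k_j$ differ, on the right, by an element of
$D^{-1}VD\subset Q$. So \eqref{F} gives
\begin{equation}\label{sum}
d\bigl(F_x(ka^tk_0),F_x(kga^tk_N)\bigr)
\le2\sum_{j=0}^Nu\bigl(xk\gamma_j(g)k_j\bigr).
\end{equation}
Because $P\subset k\Omega$, the integral of the left side over $g$ and
$k_N$ is at least $R_t(x,F_x(ka^tk_0))$, and hence at least $u_t(x)-1$.
Integrating \eqref{sum} over $g$ and all of $k,k_0,\dots,k_N$ therefore
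yields
\[u_t(x)-1\le2(N+1)\vol(\Omega)\,M_tu(x).\qedhere\]
\end{proof}

The next three lemmas provide the start, the inductive step, and the
limit of an iteration.

\begin{lem}\label{start}
For every $\epsilon>0$, there are $T\ge1$ and a map $X\to H$ that is
$T$-bounded off a set of measure at most $\epsilon$.
\end{lem}

\begin{proof}
Apply Definition~\ref{center} to $f\equiv e$, with $t=0$ and the
pseudometric $\min(d,T)$. Then
$$\frac{u_0(x)}T\le\frac1T+\int_P\int_D
\min\Bigl(\frac{|\alpha(x,gk)|}T,1\Bigr)\,d\nu(k)\,dg.$$
For each $x$, the right side tends to $0$ as $T\to\infty$. So
$B=\{u_0\ge T/2\}$ has measure at most $\epsilon$ when $T$ is large. If
$q\in Q$ and $x,xq\notin B$, then Lemma~\ref{basic}(\ref{b1}) gives
$\min(|\alpha^{f_0}(x,q)|,T)<T$. Thus $f_0$ is $T$-bounded off $B$.
\end{proof}

\begin{lem}\label{step}
There is a constant $C_1\ge2$ such that, for each $t\ge1$, there are
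$\epsilon_t,c_t>0$ with the following property. Let
$\Lambda=C_1\ell(t)$. If $f$ is $T$-bounded off $B$, where $T\ge1$ and
$\mu(B)\le\epsilon_t$, then there are $f'\colon X\to H$ and
$B',B''\subset X$ such that
\begin{enumerate}
\item $f'$ is $\Lambda T$-bounded off $B'$, and
$\mu(B')\le64\,C_0^4\,\ell(t)^2e^{-4t}\mu(B)$; and
\item $d(f,f')\le\Lambda T$ outside $B''$, and $\mu(B'')\le c_t\,\mu(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $b=C_0\ell(t)$ and $\epsilon_t=1/(8b)$. Since $\ell(t)\ge t\ge1$, we
can choose $C_1$, independent of $t$, so that
$$\Lambda>4(1+b)\quad\text{and}\quad\Lambda>2+4(t+3)\vol(P).$$
Let $T'=\Lambda T$ and $d'=\min(d,T')$. Form $f_t$ and $u_t$ with
respect to $d'$, and set $f'=f_t$.

(1) With respect to $d'$, the function $T+T'1_B$ controls $f$. So
Proposition~\ref{key} gives $u_t\le1+bT+bT'M_t1_B$. Let
$B'=\{M_t1_B>1/(4b)\}$. Outside $B'$, we have
$$u_t\le(1+b)T+T'/4<T'/2.$$
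As in the preceding proof, it follows that $f'$ is $T'$-bounded off $B'$
for the original pseudometric $d$. On $B'$, we have
$M_t(1_B-\mu(B))>1/(8b)$, so Chebyshev's inequality yields
$$\mu(B')\le64b^2\,\|M_t(1_B-\mu(B))\|_2^2
\le64b^2C_0^2e^{-4t}\mu(B).$$

(2) Let $v(x)$ be the $({\vol}\times\nu)$-measure of the set of
$(g,k)\in P\times D$ with $|\alpha^f(x,ga^tk)|>(t+3)T$. For fixed
$(g,k)$, write $ga^tk=q_1\cdots q_{t+3}$, with each $q_i\in Q$. The
inequality can hold only if one of the $t+4$ points $xq_1\cdots q_i$,
$0\le i\le t+3$, lies in $B$. Hence
$\int v\,d\mu\le(t+4)\vol(P)\mu(B)$, so $B''=\{v>1/4\}$ satisfies the
required bound with $c_t=4(t+4)\vol(P)$. For $x\notin B''$,
Lemma~\ref{basic}(\ref{b3}), applied to $d'$ with $y=e$, gives
$$d'(f(x),f'(x))\le1+2(t+3)\vol(P)\,T+2T'v(x)<T'.$$
Therefore $d(f(x),f'(x))<T'$.
\end{proof}

\begin{lem}\label{glue}
Let $T_j=T_0\Lambda^j$, where $T_0>0$ and $\Lambda\ge2$. Suppose that,
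for each $j\ge0$, the map $\phi_j\colon X\to H$ is $T_j$-bounded off a
set $E_j$, and $d(\phi_j,\phi_{j+1})\le T_{j+1}$ outside $E_j$. If
$\sum_jT_j^p\,\mu(E_j)<\infty$, then some map $f\colon X\to H$ is
controlled by a function in $\LL^p(X)$.
\end{lem}

\begin{proof}
Let $J(x)$ be the least $J\ge0$ such that $x\notin E_j$ for all
$j\ge J$. By the Borel--Cantelli lemma, it exists a.e. Put
$f(x)=\phi_{J(x)}(x)$ and $u(x)=3T_{J(x)}$. On the remaining null set,
put $f=e$ and $u=\infty$. Since $\{J=j+1\}\subset E_j$, we have
$u\in\LL^p(X)$.

Let $q\in Q$, suppose $J(x)$ and $J(xq)$ exist, and let $j$ be the
larger. Then $|\alpha^{\phi_j}(x,q)|\le T_j$. At one of the points $x$
and $xq$, we have $f=\phi_j$. At the other,
$d(f,\phi_j)\le T_0+\dots+T_j\le2T_j$. So
$|\alpha^f(x,q)|\le3T_j\le u(x)+u(xq)$.
\end{proof}

\begin{prop}\label{control}
If $p<2$, or if $L$ has no factor of real rank one, then some map
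$f\colon X\to H$ is controlled by a function in $\LL^p(X)$.
\end{prop}

\begin{proof}
In either case, $\ell(t)^{p+2}e^{-4t}\to0$. So we may fix $t$ such that
$\Lambda=C_1\ell(t)$ satisfies
$$64\,C_0^4\,\ell(t)^2e^{-4t}\le\tfrac12\Lambda^{-p}.$$
By Lemma~\ref{start}, some $\phi_0$ is $T_0$-bounded off a set $B_0$,
with $T_0\ge1$ and $\mu(B_0)\le\epsilon_t$. Apply Lemma~\ref{step}
repeatedly, always with this value of $t$. We obtain maps $\phi_j$ that
are $T_0\Lambda^j$-bounded off sets $B_j$, with
$\mu(B_j)\le2^{-j}\Lambda^{-pj}\epsilon_t$. Moreover,
$d(\phi_j,\phi_{j+1})\le T_0\Lambda^{j+1}$ outside a set $B_j''$ of
measure at most $c_t\,\mu(B_j)$. Lemma~\ref{glue} applies, with
$E_j=B_j\cup B_j''$.
\end{proof}

It remains to bound the supremum in Definition~\ref{Lp-def}. This
completes the main case.

\begin{lem}\label{sup}
If $f$ is controlled by some $u\in\LL^p(X)$, then $\alpha^{f_0}$ is an
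$\LL^p$ cocycle.
\end{lem}

\begin{proof}
Let $\Omega$ be a compact set that contains $e$, and let $y\in\Omega$.
Applying Lemma~\ref{basic}(\ref{b3}) to both $e$ and $y$, we get
$$|\alpha^{f_0}(x,y)|\le2+4\int_{\Omega P}\int_D
|\alpha^f(x,gk)|\,d\nu(k)\,dg.$$
The right side does not depend on $y$. Choose $m$ with
$\Omega PD\subset Q^m$. By the cocycle identity, each function
$|\alpha^f(\cdot,gk)|$ in the integral has $\LL^p$ norm at most
$2m\|u\|_p$. By Minkowski's inequality, the right side is in $\LL^p(X)$.
\end{proof}

\section{The remaining proofs}\label{remaining}

\subsection{Proof of the remaining case of Theorem~\ref{integrable}}
\label{rank-one}

Suppose $\ell(t)=e^t$ and $p<4$. Choose $s\in(1,2)$ with $4(s-1)>p$. By
Proposition~\ref{control}, some $f$ is controlled by a function
$u\in\LL^s(X)$. Form $f_t$ and $u_t$ with respect to $d$.

The operator $v\mapsto M_tv-\int v\,d\mu$ has norm at most $2$ on
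$\LL^1(X)$, and at most $C_0e^{-2t}$ on $\LL^2(X)$. By the Riesz--Thorin
theorem, its norm on $\LL^s(X)$ is $O(e^{-4t(s-1)/s})$. Hence the set
$A_t=\{M_tu>1+\int u\,d\mu\}$ has measure $O(e^{-4(s-1)t})$. By
Proposition~\ref{key}, there is a constant $C_2$ such that
$u_t\le C_2e^t$ outside $A_t$, for all $t\ge1$. Parts (\ref{b1}) and
(\ref{b2}) of Lemma~\ref{basic} now show that Lemma~\ref{glue} applies
to
$$\phi_j=f_{j+1},\qquad E_j=A_{j+1}\cup A_{j+2},\qquad
T_j=2C_2e^{j+1}.$$
(The series converges because $p<4(s-1)$.) Lemma~\ref{sup} completes the
proof. \qed

\subsection{Proof of Theorem~\ref{reduction}}

Because $K_1$ centralizes $\sigma(L)$, the formula
$\kappa(x,l)=\sigma(l)^{-1}\alpha(x,l)$ defines a cocycle of $L$ into
$K_1$. For $\phi\colon X\to K_1$, replacing $\alpha$ by $\alpha^\phi$
replaces $\kappa$ by $\kappa^\phi$. So, by Theorem~\ref{minimal}, we may
assume $\kappa$ takes its values in a closed subgroup $K$ for which the
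skew product $X\times K$ is $L$-ergodic. Choose $E$ as in
Theorem~\ref{Moore}. Then $U=\exp(\real E)$ is ergodic on $X\times K$.

Let $G_0$ be the set of all $g\in G$ for which there is some
$h\in N_H(K)$ with $\alpha(\cdot,g)\in hK$ a.e. By the cocycle identity,
$G_0$ is a subgroup. It contains $L$.

\medskip\noindent\emph{Step 1. $G_0$ contains $C_G(U)$.}
Let $g\in C_G(U)$, and write $A(x)=\alpha(x,g)$. For $u\in U$, expanding
both sides of $\alpha(x,ug)=\alpha(x,gu)$ gives
\begin{equation}\label{commute}
A(xu)=\kappa(x,u)^{-1}\,\sigma(u)^{-1}A(x)\,\sigma(u)\,\kappa(xg,u)
\quad\text{a.e.}
\end{equation}
Use a norm on matrices that is invariant under left and right
multiplication by $K$. Since $L$ is semisimple, $d\sigma(E)$ is
nilpotent, so
$$t\mapsto\sigma(\exp tE)^{-1}A(x)\,\sigma(\exp tE)$$
is a polynomial. For a.e.\ $x$, its norm at each integer $t$ is
$\|A(x\exp tE)\|$, and Poincar\'e recurrence shows that this does not
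tend to infinity. So the polynomial is constant. Now \eqref{commute}
reads $\kappa(x,u)A(xu)=A(x)\kappa(xg,u)$. Thus the map
$$X\times K\to H/K,\qquad(x,k)\mapsto kA(x)K,$$
is $U$-invariant, so it equals a constant $hK$ a.e. It is continuous in
$k$, so, for a.e.\ $x$, we have $kA(x)K=hK$ for all $k$. Therefore
$A(x)\in hK$ and $h^{-1}Kh\subset K$. The last inclusion is an equality,
because the two compact Lie groups have the same dimension and the same
number of components. Hence $g\in G_0$.

\medskip\noindent\emph{Step 2. $G_0=G$.}
The Lie algebra $\mathfrak g$ is a sum of irreducible $L$-modules. Each
contains a nonzero vector of $\ker(\ad E)$, because $\ad E$ is
nilpotent. So the vectors $\Ad(l)Z$, with $l\in L$ and $[E,Z]=0$, span
$\mathfrak g$. By Step~1, the one-parameter subgroups that they generate
lie in $G_0$. Thus $G_0$ contains a neighborhood of $e$, and $G$ is
connected.

\medskip\noindent\emph{Step 3. The extension of $\sigma$.}
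By Step~2, the essential value of $\alpha(\cdot,g)K$ defines a
homomorphism $\bar\sigma\colon G\to N_H(K)/K$. It is Borel, by Fubini's
theorem, so it is continuous.

Let $\mathfrak n$ and $\mathfrak k$ be the Lie algebras of $N_H(K)$ and
$K$. The form $\tr(YZ)$ is negative definite on $\mathfrak k$, so
$\mathfrak n=\mathfrak k\oplus\mathfrak m$, where $\mathfrak m$ is the
orthogonal complement. This complement is invariant under $N_H(K)$, so
it is an ideal. Conjugation by $K$ is trivial on $N_H(K)/K$, so $K$
centralizes $\mathfrak m\cong\mathfrak n/\mathfrak k$. Because $G$ is
simply connected, $d\bar\sigma\colon\mathfrak g\to\mathfrak m$
integrates to a homomorphism $\sigma'\colon G\to C_H(K)$ that lifts
$\bar\sigma$. Thus $\alpha(\cdot,g)\in\sigma'(g)K$ a.e.

Finally, let $\mathfrak l$ be the Lie algebra of $L$. For
$Y,Y'\in d\sigma(\mathfrak l)$ and $Z\in\mathfrak k$, we have
$\tr([Y,Y']Z)=\tr(Y[Y',Z])=0$. Since $\mathfrak l$ is perfect, this
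shows $d\sigma(\mathfrak l)\subset\mathfrak m$. Both $\sigma$ and
$\sigma'|_L$ lift $\bar\sigma|_L$, so they are equal. \qed

\subsection{Proof of Theorem~\ref{main} and its corollaries}
\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
Replace $G$ by its universal cover. Then $L$ is simply connected. Let
$\bar H$ be the Zariski closure of $H$. By Theorem~\ref{integrable}, the
restriction of $\alpha$ to $X\times L$ is cohomologous to an $\LL^1$
cocycle. So Theorem~\ref{FM} provides $\phi\colon X\to\bar H$, a
homomorphism $\sigma\colon L\to\bar H$, and a compact subgroup $K_1$
centralizing $\sigma(L)$, with $\alpha^\phi(\cdot,l)\in\sigma(l)K_1$
a.e.

We can move these data into $H$. Indeed, $H$ contains the identity
component of $\bar H$, which is normal and contains $\sigma(L)$. So the
double coset $H\phi(x)K_1$ is an $L$-invariant function of $x$, and
therefore equals some $Hh_0K_1$ a.e. Multiplying $\phi$ on the right by
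a $K_1$-valued map, we arrange that $\phi(x)\in Hh_0$. Now replace
$\phi$ by $\phi h_0^{-1}$, and conjugate $\sigma$ and $K_1$ by $h_0$.
Then $\phi$ and $\sigma$ take their values in $H$, so $K_1$ can be
replaced by $K_1\cap H$.

The cocycle $\alpha^\phi\colon X\times G\to H$ now satisfies the
hypotheses of Theorem~\ref{reduction}, which gives the conclusion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-hull}]
Let $\sigma$, $K$, and $\beta=\alpha^\phi$ be given by
Theorem~\ref{main}.

(1) Let $S$ be the image under $\sigma$ of the universal cover of $L$.
The Zariski closure of $SK$ has identity component $SK^\circ$, and it
contains a Zariski hull $J$ of $\beta|_{X\times L}$. There is a map
$\psi\colon X\to\GL_n(\real)/J$ with $\beta(x,l)\psi(xl)=\psi(x)$ a.e.
Because $K$ centralizes $S$, the measure $\int_Kk_*\psi_*\mu\,dk$ is
$S$-invariant. By Theorem~\ref{BDT}, $J$ contains a conjugate of $S$.
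This conjugate has trivial image in the compact group $SK^\circ/S$, so
it equals $S$. Hence $J^\circ=S\,(J\cap K)^\circ$, and $J$ is reductive.

(2) After a change on null sets, $\beta$ takes its values in $N_H(K)$.
Compact linear groups are Zariski closed, and so are their normalizers.
Zariski density therefore implies that $K$ is normal in $H$, so $K$ is
trivial. Then $\beta(\cdot,g)=\sigma(g)$ a.e. Since $\beta$ is defined
on the original group $G$, so is $\sigma$.
\end{proof}

The argument for (2), applied to the conclusion of
Theorem~\ref{reduction}, recovers \cite[Thm.~1.4]{Witte}.

\begin{proof}[Proof of Corollary~\ref{cor-lattice}]
We use the standard induction construction. Call the given cocycle
$\alpha$, choose a Borel section $s\colon\Gamma\backslash L\to L$, and
let $c(y,l)=s(y)\,l\,s(yl)^{-1}\in\Gamma$. The action
$(x,y)l=(x\,c(y,l),yl)$ makes $X\times\Gamma\backslash L$ an ergodic
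$L$-space, with the cocycle $\alpha(x,c(y,l))$. Let $\sigma$, $K$, and
$\phi$ be given by Theorem~\ref{main} for this cocycle. Note that
$\sigma(L)$ acts on $H/K$ on the right. Define
$\Phi\colon X\times L\to H/K$ by
$$\Phi(x,g)=\alpha(x,\gamma)\,\phi(x\gamma,y)\,\sigma(g)^{-1}K,
\qquad\text{where $g=\gamma s(y)$, $\gamma\in\Gamma$}.$$
The conclusion of Theorem~\ref{main} says that $\Phi(x,gl)=\Phi(x,g)$
a.e., for each $l\in L$. So $\Phi(x,g)=\psi(x)K$ a.e., for some
$\psi\colon X\to H$. On the other hand, the cocycle identity gives
$$\Phi(x,\gamma g)=\alpha(x,\gamma)\,\Phi(x\gamma,g)\,
\sigma(\gamma)^{-1}\quad\text{a.e.},$$
for each $\gamma\in\Gamma$. Therefore
$\alpha^\psi(\cdot,\gamma)\in\sigma(\gamma)K$ a.e.
\end{proof}

\end{document}
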